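# Ramsey numbers of planar graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 2013, Allen, Brightwell and Skokan showed that, for each $\Delta$, every sufficiently large $n$-vertex planar graph with maximum degree at most $\Delta$ has Ramsey number at most $12n$. They conjectured that the degree condition can be dropped. We confirm this with a smaller constant: every sufficiently large $n$-vertex planar graph has Ramsey number at most $10n$.

The method applies to all graphs with an excluded minor, and is often asymptotically sharp. For each $k\geq 13$, the largest Ramsey number of an $n$-vertex graph with treewidth at most $k$ is $(2^k+o(1))n$. For each sufficiently large $t$, the largest Ramsey number of an $n$-vertex graph with no $K_t$ minor is $(2^{t-2}+o(1))n$.

## 1 Introduction

How large must a complete graph be before every red/blue colouring of its edges contains a monochromatic copy of a given graph $H$? The least number of vertices that suffices is the *Ramsey number* $R(H)$. It is exponential in $|H|$ when $H$ is complete, but Burr and Erdős [6] conjectured in 1975 that it is linear for graphs of bounded degeneracy. This was proved for bounded-degree graphs by Chvátal, Rödl, Szemerédi and Trotter [9] in 1983, for planar graphs by Chen and Schelp [7] in 1993, and in full by Lee [17] in 2017. These proofs give very large constants. Here, we are interested in the size of the constant for planar graphs, and more generally for graphs with an excluded minor.

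In 2013, Allen, Brightwell and Skokan [1] proved that $R(H)\leq(2\chi(H)+4)n$ for large $n$-vertex graphs $H$ with bounded maximum degree and bandwidth $o(n)$. They deduced that large bounded-degree planar graphs satisfy $R(H)\leq 12n$, and conjectured that this holds for all sufficiently large planar graphs (see also [5, Section 1]). Böttcher, Taraz and Würfl [5] then proved the bound for almost all planar graphs, using that a typical planar graph has logarithmic maximum degree and hence sublinear bandwidth.

In general, however, a planar graph may have vertices of linear degree, and thus linear bandwidth. Such vertices affect the Ramsey number. In a uniformly random colouring of $K_N$, with high probability every $k$ vertices have $(2^{-k}+o(1))N$ common neighbours in each colour, so that
$$R(K_{k,n-k})\geq(2^k-o(1))n.\tag{1.1}$$
In 2019, Conlon [10] proved a matching upper bound, even for the *book* formed from $K_{k,n-k}$ by making its $k$-vertex class complete.

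We prove the conjecture of Allen, Brightwell and Skokan, in the following stronger form.

**Theorem 1.1.** *There is some $n_0$ such that every planar graph $H$ with $n\geq n_0$ vertices satisfies $R(H)\leq 10n$.*

By (1.1) with $k=2$, the constant cannot be reduced below 4. We do not determine its optimal value. Theorem 1.1 is a case of the following result.

**Theorem 1.2.** *Let $k,\ell,r\geq2$ be integers, let $0<\alpha\leq1$, and let $n$ be sufficiently large. Let $H$ be an $r$-colourable $n$-vertex graph with no $K_{k+1,\ell}$ minor. Then $R(H)\leq\lambda n$ in each of the following cases.*

- *(i) $\lambda=2^{k+1}+2r$.*
- *(ii) $k=2$, $r\geq4$ and $\lambda=2r+2$.*
- *(iii) $2^{k-1}\geq kr(r+2)$ and $\lambda=2^k+\alpha$.*

Planar graphs have no $K_{3,3}$ minor, so Theorem 1.1 follows from (ii) and the Four Colour Theorem [3]. (Five colours already give the conjectured $12n$.) The graphs on any fixed surface exclude some $K_{3,\ell}$ as a minor, so (ii) applies to them too. A connected graph $H$ satisfies $R(H)>(\chi(H)-1)(n-1)$ by [8]. With (1.1), this shows that, when $\ell$ is large, (i) is tight up to an absolute constant factor and (iii) is asymptotically tight.

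A graph with treewidth at most $k$ is $(k+1)$-colourable and has no $K_{k+1,k+1}$ minor. A graph with no $K_t$ minor is $O(t\sqrt{\log t})$-colourable [16, 20] and has no $K_{t-1,t-1}$ minor. Moreover, $K_{k,n-k}$ has treewidth at most $k$ and no $K_{k+2}$ minor. Thus (iii) and (1.1) give the following extension of Conlon's theorem.

**Corollary 1.3.** *For each $k\geq13$, the maximum of $R(H)$ over $n$-vertex graphs with treewidth at most $k$ is $(2^k+o(1))n$. For each sufficiently large $t$, the maximum over $n$-vertex graphs with no $K_t$ minor is $(2^{t-2}+o(1))n$.*

Our starting point is the method of Kathapurkar and Montgomery [15] for embedding trees with large degrees. They embed a small core using 'guide sets', and attach constant-sized subtrees using 'guide graphs', which spread the demand for vertices evenly enough for a matching to exist. We develop a version in which each constant-sized piece may be attached to the core by many edges, and the degrees are unrestricted. Section 2 sketches this and sets out the remainder of the paper.

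## 2 Preliminaries

### 2.1 Notation

We fix integers $k,\ell,r\geq2$ throughout and put $L=2r^2$. Let $\mathcal F$ be the class of graphs with no $K_{k+1,\ell}$ minor. We write $[m]=\{1,\dots,m\}$. The notation $x\ll y$ means that $x>0$ is sufficiently small in terms of $y$, $k$, $\ell$ and $r$. Constants in $O(\cdot)$ may depend on $k$, $\ell$ and $r$.

For vertex sets $A,B$ in a graph, possibly overlapping, the *density* of $(A,B)$ is the proportion of pairs in $A\times B$ which are edges. The pair is *$\varepsilon$-regular* if its density changes by at most $\varepsilon$ on passing to any $A'\subset A$ and $B'\subset B$ with $|A'|\geq\varepsilon|A|$ and $|B'|\geq\varepsilon|B|$. If such a pair has density $d$, then, for each such $B'$, at most $\varepsilon|A|$ vertices of $A$ have fewer than $(d-\varepsilon)|B'|$ neighbours in $B'$.

A *weighted graph* has a vertex set $[m]$, a symmetric function $d\colon[m]^2\to[0,1]$ and a *vertex mass* $\mu_0>0$. For $U\subset[m]$ and $u\colon[m]\to\mathbb R$, let
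$$\mu(U)=\mu_0|U|\qquad\text{and}\qquad\int_Uu=\mu_0\sum_{j\in U}u(j),$$
where we omit $U$ from the integral if $U=[m]$. Vertices $i,j$ are *adjacent* if $d(i,j)>0$, and $j$ is *looped* if it is adjacent to itself. We write $N(j)$ for the set of vertices adjacent to $j$, and $\overline N(j)=[m]\setminus N(j)$. A *$p$-clique* is a sequence $(j_1,\dots,j_p)$ in which $j_c$ and $j_{c'}$ are adjacent whenever $c\neq c'$. In particular, a looped vertex may be repeated. A *clique* is an $r$-clique.

Let $V_1,\dots,V_m$ be disjoint sets of $n'$ vertices, called *clusters*, in a graph into which we wish to embed an $n$-vertex graph. The *$(\varepsilon,\delta)$-reduced graph* is the weighted graph with $\mu_0=n'/n$ in which $d(i,j)$ is the density of $(V_i,V_j)$ if this pair is $\varepsilon$-regular with density at least $\delta$, and is 0 otherwise. This includes the case $i=j$.

### 2.2 Proof sketch

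Partition $H$ into $r$ independent *classes*. We will remove a very small *core* from $H$, leaving components of constant size, which we call *pieces*. Some core vertices are designated as *hubs*. Each piece has neighbours among at most $k$ hubs and, once the hubs are deleted, almost every vertex is far from the core.

We embed the core into a clique $Q$ of a reduced graph, with one entry of $Q$ for each class. The clusters of $Q$ are too small for the pieces, so each piece is mostly embedded into some other clique $J$. As we move into the piece from its boundary, we change $Q$ into $J$ one entry at a time, much as in proofs of the bandwidth theorem [4]. The hubs cannot be left behind in this way, as they may be adjacent to the whole piece. Their common neighbourhoods therefore limit the space available.

In Section 2.2.1, we define *rich* cliques, for which there is enough space, and deduce Theorem 1.2 from two results about them. These are proved in Sections 3 and 4. Sections 2.3 and 2.4 contain the results we quote and the decomposition of $H$.

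#### 2.2.1 Main tools and deduction of Theorem 1.2

**Definition 2.1.** Let $\sigma>0$ and let $Q=(q_1,\dots,q_r)$ be a clique in a weighted graph. A *request* consists of

- a sequence $T=(t_1,\dots,t_k)\in[r]^k$,
- a set $E\subset[m]$ with $\mu(E)\leq\sigma$,
- numbers $s_1,\dots,s_r\geq0$ with sum 1, and
- non-increasing functions $f_j\colon[0,1]\to[0,\infty)$, $j\in[m]$.

Given a request, and taking empty products to be 1, let
$$w_c(j)=\prod_{i\in[k]:\,t_i\neq c}d(q_{t_i},j)\qquad\text{and}\qquad\|f\|=\mu_0\sum_{j\in[m]}\int_0^1f_j(x)\,\mathrm dx.$$
A clique $J=(j_1,\dots,j_r)$ is

- *admissible* if, for each $c\in[r]$, either $j_c=q_c$, or both $j_c\notin E$ and $w_c(j_c)>0$;
- *reachable* if there are admissible cliques $Q=J^0,J^1,\dots,J^L=J$, each differing from the previous one in at most one entry;
- *cheap* if it has no entry in $E$ and $(1+\sigma)\sum_{c\in[r]}s_cf_{j_c}(w_c(j_c))\leq\|f\|$.

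We say $Q$ is *$\sigma$-rich* if, for every request, some clique is both reachable and cheap.

In our application, a request describes one piece. The classes of its hubs are listed in $T$, the set $E$ contains the clusters in which these hubs behave atypically, and $s_c$ is the proportion of the piece in class $c$. A vertex in class $c$ can then use about a $w_c(j)$ proportion of $V_j$, or more. The function $f_j$ lists prices for the vertices of $V_j$ in decreasing order, so that any subset of this proportion contains a vertex costing at most $f_j(w_c(j))$.

Our first tool embeds $H$ using a rich clique.

**Theorem 2.2.** *Let $1/n\ll1/M\ll\varepsilon\ll\delta,\sigma,1/\lambda\leq 1$. Let $G$ be a graph with disjoint vertex sets $V_1,\dots,V_m$ of size $n'$, where $1/\varepsilon\leq m\leq M$ and $n\leq mn'\leq\lambda n$. Suppose the $(\varepsilon,\delta)$-reduced graph has a $\sigma$-rich clique.*

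*Then $G$ contains every $r$-colourable $n$-vertex graph in $\mathcal F$.*

Our second tool finds a rich clique. Call two weighted graphs with the same vertices and vertex mass, and with weights $d_R$ and $d_B$, *$\sigma$-complementary* if each vertex $i$ is looped in at least one of them and satisfies $\int|1-d_R(i,\cdot)-d_B(i,\cdot)|\leq\sigma$.

**Theorem 2.3.** *Let $\sigma\ll\alpha\leq1$, and let $\lambda$ be as in one of the cases of Theorem 1.2. Of any two $\sigma$-complementary weighted graphs with $\lambda-\sigma\leq\mu([m])\leq\lambda$, at least one has a $\sigma$-rich clique.*

We combine these using the following form of Szemerédi's regularity lemma, due to Conlon, Fox and Wigderson.

**Lemma 2.4** ([11, Lemma 2.1]). *For each $\varepsilon>0$ and $M_0$ there is some $M$ such that every sufficiently large graph has a vertex partition $V_1,\dots,V_m$ as follows. We have $M_0\leq m\leq M$, and the sizes of the parts differ by at most 1. For each $i$, the pair $(V_i,V_i)$ is $\varepsilon$-regular, and $(V_i,V_j)$ is $\varepsilon$-regular for all but at most $\varepsilon m$ values of $j$.*

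*Proof of Theorem 1.2 from Theorems 2.2 and 2.3.* Take $1/n\ll1/M\ll\varepsilon\ll\delta\ll\sigma\ll\alpha$, and colour the edges of $K_{\lfloor\lambda n\rfloor}$ red and blue. Apply Lemma 2.4 to the red graph with $\varepsilon/3$ and $M_0=\lceil1/\varepsilon\rceil$. Delete at most one vertex from each part so that all parts have the same size $n'$. As $n$ is large, each pair which was regular is now $\varepsilon$-regular in both colours.

Let $d_R$ and $d_B$ be the weights of the red and blue $(\varepsilon,\delta)$-reduced graphs. For each regular pair, including each pair with $i=j$, we have $1-2\delta\leq d_R(i,j)+d_B(i,j)\leq1$. Since $(2\delta+\varepsilon)\lambda\leq\sigma$, the reduced graphs are $\sigma$-complementary. Also, $\lambda-\sigma\leq mn'/n\leq\lambda$. One of them has a $\sigma$-rich clique by Theorem 2.3, and Theorem 2.2 gives a copy of $H$ in that colour. ∎

#### 2.2.2 Proof sketch of Theorem 2.2

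In [15], each leaf to be attached to the core is offered only its neighbours in a guide graph. The guide graphs are arranged so that, if each leaf chose uniformly among its offers, every host vertex would be chosen at most once in expectation. Hall's theorem then attaches all the leaves.

We give each piece $P$ a *guide*, which is a probability distribution on the embeddings of the whole of $P$ that fit the embedded core. We want each host vertex to be used with probability a little less than $|P|/n$. By the minimax theorem, it is enough that $P$ can be embedded cheaply whatever prices are put on the host vertices, and this is what richness provides. The guides together form a fractional matching in a hypergraph with edges of bounded size. A theorem of Kahn, in place of Hall's theorem, then embeds almost all the pieces disjointly. The few that remain fit into the clusters of $Q$.

### 2.3 Matching and analytic tools

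We use Kahn's fractional version of the Frankl–Rödl–Pippenger theorem.

**Theorem 2.5** ([14]). *Let $\zeta\ll\gamma,1/K$. Give non-negative weights, with total $W\geq1/\zeta$, to the edges of a hypergraph whose edges have at most $K$ vertices. Suppose the edges containing any one vertex have total weight at most 1, and those containing any two distinct vertices have total weight at most $\zeta$. Then there is a matching with at least $(1-\gamma)W$ edges.*

We also need the inequality behind Conlon's theorem on books.

**Lemma 2.6** ([10, Lemma 8]). *If $x_1,\dots,x_k\in[0,1]$, then $\prod_ix_i+\frac1k\sum_i(1-x_i)^k\geq2^{1-k}$.*

### 2.4 Structural lemmas

Given an ordering $<$ of $V(H)$, let $W(v)$ be the set of vertices $z$ for which some path of length at most $2L$ from $v$ to $z$ has $z$ as its least vertex. Note that $v\in W(v)$. As graphs in $\mathcal F$ have no $K_{k+1+\ell}$ minor, they have the following known properties.

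**Lemma 2.7.** *There is an integer $b=b(k,\ell,r)$, and for each $\beta>0$ an integer $K(\beta)$, such that the following hold for all $H\in\mathcal F$.*

- *(i) $H$ has at most $b|H|$ edges.*
- *(ii) $V(H)$ has an ordering in which $|W(v)|\leq b$ for each $v$.*
- *(iii) At most $\beta|H|$ vertices can be deleted from $H$ so that each remaining component has at most $K(\beta)$ vertices.*

Part (i) is due to Mader [18], and (ii) is the boundedness of the weak colouring numbers (see [13]). For (iii), the separator theorem of Alon, Seymour and Thomas [2] splits a $p$-vertex component into components of size at most $2p/3$ by deleting $O(\sqrt p)$ vertices. Do this while some component has more than $K$ vertices, charging $O(1/\sqrt p)$ to each of its vertices. Each vertex is charged $O(1/\sqrt K)$ in total.

The next lemma is also standard. Its two proofs follow arguments of Ossona de Mendez, Oum and Wood [19] and Drange et al. [12], respectively. Given $S\subset V(H)$, say that $x\notin S$ *sees* $z\in S$ if some path of length at most 2 from $x$ to $z$ meets $S$ only in $z$.

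**Lemma 2.8.** *There is some $C=C(k,\ell,r)$ such that the following hold for all $H\in\mathcal F$.*

- *(i) If $Z\subset V(H)$, then any family of disjoint connected sets in $H-Z$, each with more than $k$ neighbours in $Z$, has at most $C|Z|$ members.*
- *(ii) Each $S_0\subset V(H)$ lies in a set $S$ with $|S|\leq C|S_0|$ such that each vertex outside $S$ sees at most $C$ vertices of $S$.*

*Proof.* For (i), choose a set $Z_P\subset Z$ of $k+1$ neighbours of each member $P$. Start with the edgeless graph $F$ on $Z$. For each $P$ in turn, add to $F$ one missing edge inside $Z_P$ if there is one. The final graph $F$ is a minor of $H$, so at most $b|Z|$ members add an edge. For every other member, $F[Z_P]$ is complete. As $F$ is $2b$-degenerate, it has at most $4^b|Z|$ non-empty complete subgraphs. As $H\in\mathcal F$, no set equals $Z_P$ for $\ell$ members $P$. There are thus at most $(b+4^b\ell)|Z|$ members.

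For (ii), we maintain a set $S$ partitioned into connected *bags*, starting with $S_0$ partitioned into singletons. If some $x\notin S$ sees vertices in $b+1$ different bags, form a new bag from $x$ and the interior vertices of $b+1$ paths witnessing this. The new bag has at most $b+2$ vertices and is adjacent to $b+1$ earlier bags. After $t$ steps, contracting the bags gives a minor with $|S_0|+t$ vertices and at least $(b+1)t$ edges, so $t\leq b|S_0|$. When the process stops, $|S|\leq(b+1)^2|S_0|$ and each vertex outside $S$ sees at most $b(b+2)$ vertices. ∎

Following Chen and Schelp [7], an ordering $\prec$ of $V(H)$ is an *$a$-arrangement* if, for each $x$, at most $a$ vertices $z\preceq x$ are adjacent to some neighbour $y\succ x$ of $x$. This has two consequences.

- **A1** Each vertex has at most $a$ earlier neighbours.
- **A2** For each $x$, as $y$ ranges over the later neighbours of $x$, the set $\{z\in N_H(y):z\prec x\}$ takes at most $2^a$ values.

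We can now decompose $H$. Below, $S$ is the core and $Z$ is the set of hubs.

**Lemma 2.9.** *There is some $a=a(k,\ell,r)$ such that, for each $\xi>0$, there is some $K$ with the following property. Every $n$-vertex $H\in\mathcal F$ has sets $Z\subset S\subset V(H)$ and a function $h\colon V(H)\setminus S\to\{0,\dots,L\}$ such that the following hold.*

- **P1** *$|S|+|\{y:h(y)<L\}|\leq\xi n$.*
- **P2** *Each component of $H-S$ has at most $K$ vertices and at most $k$ neighbours in $Z$.*
- **P3** *$|h(x)-h(y)|\leq1$ for each edge $xy$ of $H-S$, and $h(y)=0$ if $y$ has a neighbour in $S\setminus Z$.*
- **P4** *$H$ has an $a$-arrangement in which the vertices of $S$ come first.*

*Proof.* Take $C\geq b$ satisfying Lemma 2.8, and an ordering $<$ from Lemma 2.7(ii). Let the *load* of $z$ be the number of vertices $v$ with $z\in W(v)$, so that the loads sum to at most $Cn$. Let $D_0=1$ and, for each $i\geq0$, let
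$$\beta_i=\frac{\xi}{8C^2D_i},\qquad K_i=K(\beta_i),\qquad D_{i+1}=\frac{2C^2K_i}{\beta_i}.$$
We may assume $\xi\leq1$, so the $D_i$ increase. There is then some $i<\lceil2C/\xi\rceil$ for which the loads lying in $(D_i,D_{i+1}]$ sum to at most $\xi n/2$. Fix such an $i$, noting that $K_i$ is bounded independently of $H$. Call $v$ *ordinary* if no vertex of $W(v)$ has its load in this interval. All but at most $\xi n/2$ vertices are ordinary.

Let $Z$ be the set of vertices with load greater than $D_{i+1}$, so that $|Z|\leq\beta_in/(2CK_i)$. Take a set $B$ of at most $\beta_in$ vertices such that each component of $H-B$ has at most $K_i$ vertices. Let $S_0$ consist of $Z$, $B$, and the components of $H-Z-B$ with more than $k$ neighbours in $Z$. By Lemma 2.8(i),
$$|S_0|\leq\beta_in+(1+CK_i)|Z|\leq2\beta_in.$$
Let $S\supset S_0$ be given by Lemma 2.8(ii). Then $|S|\leq\xi n/(4CD_i)$, and **P2** holds.

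Let $h(y)=\min\{L,\operatorname{dist}_{H-Z}(y,S\setminus Z)-1\}$, so that **P3** holds. Suppose $v\notin Z$ is ordinary and is joined to $v'$ by a path of length at most $2L$ in $H-Z$. The least vertex of this path lies in $W(v)\cap W(v')$, and hence has load at most $D_i$. Given $v$, there are therefore at most $CD_i$ possibilities for $v'$. It follows that each vertex of $S\setminus Z$ is within distance $L$, in $H-Z$, of at most $CD_i$ ordinary vertices. Thus
$$|S|+|\{y:h(y)<L\}|\leq|S|+CD_i|S|+\xi n/2\leq\xi n,$$
which is **P1**.

Finally, let $\prec$ list $S$ and then $V(H)\setminus S$, each according to $<$. Suppose that $z\prec x\prec y$ and that $y$ is adjacent to $x$ and $z$. If $x\notin S$, then $y\notin S$, so either $z\in S$ and $x$ sees $z$, or $z<x<y$ and $z\in W(x)$. If $x\in S$, then $z\in S$ and $z<x$. In this case, either $z<y$ and $z\in W(x)$, or $y<z<x$, so that $y\in W(x)\setminus S$ and $y$ sees $z$. Counting also $x\in W(x)$, we obtain **P4** with $a=C(C+1)$. ∎

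## 3 Embedding with guides

Here we prove Theorem 2.2. Take its hypotheses, let $Q=(q_1,\dots,q_r)$ be a $\sigma$-rich clique, and let $V_Q=\bigcup_cV_{q_c}$. Choose further constants so that
$$1/n\ll\gamma\ll1/K\ll\xi\ll1/M\ll\varepsilon\ll\eta\ll\delta,\sigma,1/\lambda.$$
As $n'\geq n/M$, we have $\xi n\leq\varepsilon n'$.

Let $H\in\mathcal F$ have $n$ vertices and a proper colouring $\kappa\colon V(H)\to[r]$. Take $Z$, $S$, $h$ and an $a$-arrangement $\prec$ from Lemma 2.9, recalling that $a$ depends only on $k$, $\ell$ and $r$. The *pieces* are the vertex sets of the components of $H-S$. For each $y\notin S$, let $I_y=N_H(y)\cap S$.

We embed the core in Section 3.1, find the guides in Section 3.2, and assemble the embedding in Section 3.3.

### 3.1 Embedding the core

For a partial embedding $\phi$ and a set $I$ of embedded vertices, let $N_\phi(I)$ be the common neighbourhood of $\phi(I)$ in $G$, where $N_\phi(\emptyset)=V(G)$. If $I\subset S$, say that $j\in[m]$ is *good for $I$* if
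$$|N_\phi(I)\cap V_j|\geq n'\prod_{x\in I}\big((1-\eta)\,d(q_{\kappa(x)},j)\big).\tag{3.1}$$
We embed each core vertex into a guide set which keeps almost all indices good for its unembedded neighbours. As in [7], the arrangement ensures that this imposes only boundedly many conditions, however large the degree is.

**Lemma 3.1.** *There is an embedding $\phi$ of $H[S]$ into $G[V_Q]$ such that, for each $y\notin S$, every entry of $Q$ is good for $I_y$, and at most $a\sqrt\varepsilon\,m$ indices are not good for $I_y$.*

*Proof.* We embed the vertices $x\in S$ in the order $\prec$, with $\phi(x)\in V_{q_{\kappa(x)}}$. We maintain the following property, which is trivial at the start. If $I$ is the set of embedded neighbours of an unembedded vertex of $H$, then every entry of $Q$ is good for $I$, and at most $|I|\sqrt\varepsilon\,m$ indices are not good for $I$. By **A1**, any such $I$ has size at most $a$.

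Let $x$ be the next vertex and let $c=\kappa(x)$. No neighbour of $x$ is in class $c$, and $Q$ is a clique. Hence at least $(\delta/2)^an'$ vertices of $V_{q_c}$ are adjacent to the images of all the embedded neighbours of $x$. Call these *candidates*.

Let $I$ be the set of embedded neighbours of a later neighbour of $x$, and let $j$ be good for $I$. Say that $v\in V_{q_c}$ *spoils* $j$ if $j$ would not be good for $I\cup\{x\}$ on setting $\phi(x)=v$. If the product in (3.1) for $I\cup\{x\}$ is 0, then no vertex spoils $j$. Otherwise, $|N_\phi(I)\cap V_j|\geq(\delta/2)^an'\geq\varepsilon n'$, and $(V_{q_c},V_j)$ is $\varepsilon$-regular with some density $d\geq\delta$. Since $d-\varepsilon\geq(1-\eta)d$, at most $\varepsilon n'$ vertices spoil $j$.

Thus at most $r\varepsilon n'$ vertices spoil an entry of $Q$, and at most $\sqrt\varepsilon\,n'$ vertices spoil more than $\sqrt\varepsilon\,m$ indices. Discard these for each of the at most $2^a$ sets $I$ allowed by **A2**, and discard the vertices already used. At least
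$$\big((\delta/2)^a-2^a(r\varepsilon+\sqrt\varepsilon)-\varepsilon\big)n'>0$$
candidates remain. Embedding $x$ to any of them maintains the property. ∎

Fix such an embedding $\phi$. Note that, for each $y\notin S$,
$$|N_\phi(I_y)\cap V_{q_{\kappa(y)}}|\geq(\delta/2)^an'\geq\eta n'.\tag{3.2}$$

### 3.2 Embedding constant-sized pieces

We first show that a few pieces can be embedded into suitable prescribed sets, with many choices for each vertex.

**Lemma 3.2.** *Let $U$ be a union of pieces and let $\phi(S)\subset F\subset V(G)$, with $|U|,|F|\leq\varepsilon n'$. Let $\psi\colon U\to[m]$ map adjacent vertices of $H$ to adjacent vertices of the reduced graph. For each $y\in U$, let $A_y\subset V_{\psi(y)}$ depend only on $\kappa(y)$ and $h(y)$, and satisfy $|A_y\cap N_\phi(I_y)|\geq\eta n'$.*

*Then there is a random extension of $\phi$ to an embedding of $H[S\cup U]$ in which the vertices $y\in U$ are embedded in turn, each uniformly into a subset of $A_y\setminus F$ which has size at least $\varepsilon n'$ and is determined by the previous choices.*

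*Proof.* Embed $U$ in the order $\prec$. For each unembedded $y\in U$, let $C_y$ be the set of vertices in $A_y$ adjacent to the images of all the embedded neighbours of $y$. We maintain that $|C_y|\geq(\delta/2)^i\eta n'$, where $i\leq a$ is the number of embedded neighbours of $y$ in $U$.

Let $x$ be the next vertex. By **A2**, the later neighbours $y$ of $x$ have at most $2^ar(L+1)$ different sets $C_y$. For each of these, by regularity, at most $\varepsilon n'$ vertices of $V_{\psi(x)}$ have fewer than $\delta|C_y|/2$ neighbours in $C_y$. Remove from $C_x$ all such vertices, the vertices of $F$, and the vertices already used. As $\varepsilon\ll\eta,\delta$, at least $\varepsilon n'$ vertices remain. Embed $x$ to one of them uniformly at random. ∎

For a piece $P$, let $P^*=\{y\in P:h(y)=L\}$. A *guide* for $P$ is the distribution of a random extension $\phi_P$ of $\phi$ to an embedding of $H[S\cup P]$ with the following properties.

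- **Q1** $\phi_P(P^*)$ is always disjoint from $V_Q$.
- **Q2** $\mathbb P(\phi_P(y)=v)\leq(\varepsilon n')^{-1}$ for all $y\in P$ and $v\in V(G)$.
- **Q3** $\mathbb P(\phi_P(y)=v,\ \phi_P(y')=v')\leq(\varepsilon n')^{-2}$ for all distinct $y,y'\in P$ and all $v,v'\in V(G)$.

**Lemma 3.3.** *Each piece $P$ has a guide such that, for each $v\in V(G)$,*
$$\mathbb P(v\in\phi_P(P^*))\leq\frac{|P|}{(1+\sigma/2)n}.$$

*Proof.* The guides for $P$ form a compact convex set. By the minimax theorem, it therefore suffices to find, for each probability measure $\pi$ on $V(G)$, a guide with
$$\mathbb E\,\pi(\phi_P(P^*))\leq\frac{|P|}{(1+\sigma/2)n}.\tag{3.3}$$

Fix $\pi$. Let $Z_P$ be the set of neighbours of $P$ in $Z$, so that $|Z_P|\leq k$ by **P2**. Put $\theta=(1+\sigma/2)/(1+\sigma)$, and form a request as follows.

- Let $T$ list the classes of the vertices of $Z_P$, with multiplicity, padded arbitrarily to length $k$.
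- Let $E$ consist of $q_1,\dots,q_r$ and every index which is not good for some $I_y$ with $y\in P$ and $h(y)\geq1$.
- Let $s_c$ be the proportion of $P$ in class $c$.
- For $x>0$, let $f_j(x)$ be the $\lceil\theta xn'\rceil$-th largest of the numbers $\pi(v)$, $v\in V_j$. Let $f_j(0)$ be the largest.

By **P3**, $I_y\subset Z_P$ whenever $y\in P$ and $h(y)\geq1$. Hence Lemma 3.1 gives $|E|\leq r+2^ka\sqrt\varepsilon\,m$. As $m\geq1/\varepsilon$, we have $\mu(E)\leq\lambda|E|/m\leq\sigma$, so this is indeed a request. Furthermore, $\int_0^1f_j(x)\,\mathrm dx\leq\pi(V_j)/(\theta n')$ for each $j$, so $\|f\|\leq1/(\theta n)$.

As $Q$ is $\sigma$-rich, there are admissible cliques $Q=J^0,\dots,J^L=(j_1,\dots,j_r)$, each differing from the previous one in at most one entry, such that $j_1,\dots,j_r\notin E$ and
$$\sum_{c\in[r]}s_cf_{j_c}(w_c(j_c))\leq\frac1{(1+\sigma/2)n}.\tag{3.4}$$
For each $y\in P$, let $\psi(y)$ be entry $\kappa(y)$ of $J^{h(y)}$. If $xy$ is an edge of $H[P]$, then $\kappa(x)\neq\kappa(y)$ and, by **P3**, the cliques $J^{h(x)}$ and $J^{h(y)}$ differ in at most one entry. One of these cliques thus has $\psi(x)$ and $\psi(y)$ in positions $\kappa(x)$ and $\kappa(y)$, so $\psi(x)$ and $\psi(y)$ are adjacent.

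Let $A_y=V_{\psi(y)}$ for each $y\in P\setminus P^*$. For each $y\in P^*$ in class $c$, let
$$A_y=\{v\in V_{j_c}:\pi(v)\leq f_{j_c}(w_c(j_c))\},$$
which omits at most $\theta w_c(j_c)n'$ vertices of $V_{j_c}$.

We check that $|A_y\cap N_\phi(I_y)|\geq\eta n'$ for each $y\in P$. Let $c=\kappa(y)$ and $j=\psi(y)$. If $j=q_c$, then $j\in E$, so $y\notin P^*$ and (3.2) applies. Otherwise $h(y)\geq1$ and, by admissibility, $j\notin E$ and $w_c(j)\geq\delta^k$. Now $j$ is good for $I_y$, and $I_y$ consists of vertices of $Z_P$ outside class $c$. Therefore $|N_\phi(I_y)\cap V_j|\geq(1-\eta)^kw_c(j)n'$, and
$$|A_y\cap N_\phi(I_y)|\geq\big((1-\eta)^k-\theta\big)w_c(j)n'\geq\eta n'.$$

Apply Lemma 3.2 with $U=P$ and $F=\phi(S)$. The resulting random extension satisfies **Q2** and **Q3**, and it satisfies **Q1** as $j_1,\dots,j_r\notin E$. By (3.4) and the choice of the sets $A_y$, it satisfies (3.3). ∎

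### 3.3 Proof of Theorem 2.2

*Proof of Theorem 2.2.* Take a guide from Lemma 3.3 for each piece. Form a hypergraph whose vertices are the pieces and the vertices of $G$. For each piece $P$ and each possible value $A$ of $\phi_P(P)$, include the edge $\{P\}\cup A$ with weight $\mathbb P(\phi_P(P)=A)$. Each edge has at most $K+1$ vertices.

The weight at each piece is 1. The total weight is thus the number of pieces, which lies between $n/(2K)$ and $n$. By Lemma 3.3, **Q2** and **P1**, the weight at each $v\in V(G)$ is at most
$$\sum_P\frac{|P|}{(1+\sigma/2)n}+\sum_P\frac{|P\setminus P^*|}{\varepsilon n'}\leq\frac1{1+\sigma/2}+\frac{\xi M}{\varepsilon}\leq1.$$
No edge contains two pieces. By **Q2**, the edges containing a given piece and a given vertex of $G$ have weight at most $K/(\varepsilon n')$. By **Q3**, those containing two given vertices of $G$ have weight at most $nK^2/(\varepsilon n')^2$. Both bounds tend to 0 as $n\to\infty$.

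By Theorem 2.5, some matching covers all but at most $\gamma n$ pieces. As $H$ has no edges between pieces, this extends $\phi$ to an embedding of $H-U$, where $U$ is a union of pieces with $|U|\leq\gamma Kn\leq\varepsilon n'$.

Let $F$ be the set of vertices of $V_Q$ used so far. By **Q1** and **P1**, $|F|\leq\xi n\leq\varepsilon n'$. By (3.2), we may apply Lemma 3.2 with $\psi(y)=q_{\kappa(y)}$ and $A_y=V_{q_{\kappa(y)}}$. This embeds $U$ into $V_Q\setminus F$ and completes the copy of $H$. ∎

## 4 Rich cliques from colourings

It remains to prove Theorem 2.3. In common with [1, 10, 11], we consider the clusters with the more popular internal colour, say red, and either succeed in red or find a blue clique among them. We first give ways to find cheap and reachable cliques, and then show that a suitable blue clique is rich.

### 4.1 Choosing cliques greedily

In the next two lemmas, we are given a weighted graph and $\sigma>0$. Our test for cheapness resembles Hall's condition.

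**Lemma 4.1.** *Fix a clique $Q$ and a request, and let $J=(j_1,\dots,j_r)$ be a clique. Suppose that, for each $c\in[r]$, there are a set $U_c\subset[m]\setminus E$ and a function $0\leq u_c\leq w_c$ such that $j_c\in U_c$ minimises $f_j(u_c(j))$ over $j\in U_c$. Let $\rho_c=\int_{U_c}u_c$. If*
$$\max_{c\in I}\rho_c\geq(1+\sigma)\sum_{c\in I}s_c\quad\text{for each non-empty }I\subset[r],\tag{4.1}$$
*then $J$ is cheap.*

*Proof.* Let $\tau_c=f_{j_c}(u_c(j_c))$, so that $\tau_c\geq f_{j_c}(w_c(j_c))$. For $t\geq0$, let $I_t=\{c:\tau_c>t\}$. If $c\in I_t$ and $j\in U_c$, then $f_j>t$ throughout $[0,u_c(j)]$. Hence, by (4.1),
$$\mu_0\sum_{j\in[m]}\int_0^1\mathbf 1_{\{f_j(x)>t\}}\,\mathrm dx\geq(1+\sigma)\sum_{c\in I_t}s_c.$$
Integrating over $t\geq0$ gives $\|f\|\geq(1+\sigma)\sum_cs_c\tau_c$. ∎

Call $u\colon[m]\to[0,1]$ *tileable* if $\int u\geq1+2\sigma$ and every unlooped vertex $j$ with $u(j)>0$ satisfies
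$$\int_{\overline N(j)}u\leq\frac1r\Big(\Big(\int u\Big)-\sigma\Big).$$

**Lemma 4.2.** *Let $u$ be tileable.*

- *(i) Given a clique $Q$ and a request with $u\leq w_c$ for all $c$, there is a cheap clique in the support of $u$ which contains at most one distinct looped vertex.*
- *(ii) If $x$ is looped and $u\leq d(x,\cdot)^k$, then $(x,\dots,x)$ is $\sigma$-rich.*

*Proof.* For (i), relabel the classes so that $s_1\geq\dots\geq s_r$. Let $U_1=\{j\notin E:u(j)>0\}$. Given $U_c$, choose $j_c\in U_c$ minimising $f_j(u(j))$. If $j_c$ is unlooped, let $U_{c+1}=U_c\cap N(j_c)$. If it is looped, let $j_{c'}=j_c$ and $U_{c'}=U_c$ for all $c'>c$, and stop. For each $c$,
$$\int_{U_c}u\geq\Big(1-\frac{c-1}r\Big)\Big(\Big(\int u\Big)-\sigma\Big)\geq(1+\sigma)(s_c+\dots+s_r).$$
The middle term is positive, so each choice is possible and we obtain a clique. Taking $c=\min I$ verifies (4.1), so this clique is cheap.

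For (ii), let $Q=(x,\dots,x)$. For any request, $w_c\geq d(x,\cdot)^k\geq u$ for all $c$, so (i) gives a cheap clique in $N(x)\setminus E$. We reach it by replacing the entries of $Q$ one at a time. ∎

**Lemma 4.3.** *Let $U\subset X\subset[m]$, and suppose that any $p$ vertices of $X$, not necessarily distinct, have a common neighbour in $U$. Then any $p$-clique in $X$ can be changed into any $p$-clique in $U$ in at most $p^2$ steps, each of which replaces one entry by a vertex of $U$ and results in a $p$-clique.*

*Proof.* Let $(j_1,\dots,j_p)$ be the target, and suppose the first $i-1$ entries are correct. For $i'=i+1,\dots,p$ in turn, replace entry $i'$ by a common neighbour in $U$ of $j_i$ and the other $p-1$ current entries. Entry $i$ can now be replaced by $j_i$. This takes at most $p$ steps for each $i$. ∎

### 4.2 Proof of Theorem 2.3

*Proof of Theorem 2.3.* Call the two weighted graphs red and blue, with subscripts $R$ and $B$, and suppose neither has a $\sigma$-rich clique. Let $X$ and $Y$ be the sets of vertices looped in red and in blue, respectively, so that $X\cup Y=[m]$.

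Let $x\in X$. The support of $d_R(x,\cdot)^k\mathbf 1_X$ is looped in red, so Lemma 4.2(ii) implies that $\int_Xd_R(x,\cdot)^k<1+2\sigma$. By complementarity, for each $x\in X$,
$$\mu(X\cap\overline N_B(x))\leq\int_X(1-d_B(x,\cdot))^k\leq1+O(\sigma).\tag{4.2}$$
The same holds for $Y$ with the colours exchanged. By symmetry, assume that $\mu(X)\geq\lambda/2-\sigma$. In each case, we will reach a contradiction by finding a $\sigma$-rich blue clique $Q$ in $X$.

We begin with some observations, valid for any blue clique $Q$ in $X$ and any request. By (4.2), any $i\leq k+r$ vertices of $X$ have a common blue neighbourhood in $X\setminus E$ with mass at least
$$\mu(X)-i-O(\sigma).\tag{4.3}$$
Let $w(j)=\prod_{i\in[k]}d_B(q_{t_i},j)$, so that $w\leq w_c$ for all $c$, and let $X_T=\{j\in X\setminus E:w(j)>0\}$. By Lemma 2.6 and (4.2), each $U\subset X$ satisfies
$$\int_Uw\geq2^{1-k}\mu(U)-1-O(\sigma).\tag{4.4}$$
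In Cases (i) and (iii), $\mu(X)\geq k+r+1$, so any $r$ vertices of $X$ have a common blue neighbour in $X_T$. Lemma 4.3 then gives the following.

- **R** In Cases (i) and (iii), each blue clique in $X_T$ can be reached from $Q$ through admissible cliques in at most $r^2$ steps.

**Case (i).** Here $\mu(X)\geq2^k+r-\sigma$. Using (4.2), greedily choose a blue clique $Q$ in $X$, and take any request. For $c=1,\dots,r$, let $U_c$ be the set of common blue neighbours of $j_1,\dots,j_{c-1}$ in $X_T$, and choose $j_c\in U_c$ minimising $f_j(w(j))$. By (4.3) and (4.4),
$$\int_{U_c}w\geq2^{1-k}(2^k+1)-1-O(\sigma)\geq1+\sigma.$$
Thus $(j_1,\dots,j_r)$ exists and is cheap by Lemma 4.1. It is reachable by **R**, so $Q$ is $\sigma$-rich.

**Case (ii).** Here $k=2$, $r\geq4$ and $\mu(X)\geq r+1-\sigma$. Again choose a blue clique $Q$ in $X$ and take any request. We save space by treating last the classes which contain a hub, since they need to be adjacent to fewer hubs.

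Let $p=r-|\{t_1,t_2\}|$. Relabel the classes so that $\{t_1,t_2\}=\{p+1,\dots,r\}$, $s_1\geq\dots\geq s_p$ and, if $p=r-2$, also $s_{r-1}\geq s_r$. For $c=1,\dots,r$, let $U_c'$ be the set of common blue neighbours of $j_1,\dots,j_{c-1}$ in $X\setminus E$. Let $U_c=\{j\in U'_c:w_c(j)>0\}$, and choose $j_c\in U_c$ minimising $f_j(w_c(j))$.

By (4.3), $\mu(U'_c)\geq r+2-c-O(\sigma)$. We estimate $\rho_c=\int_{U_c}w_c=\int_{U_c'}w_c$. If $c\leq p$, then $w_c=w$, and (4.4) gives $\rho_c\geq(r-c)/2-O(\sigma)$. If $p=r-1$, then $w_r=1$. If $p=r-2$ and $c>p$, then $w_c=d_B(q,\cdot)$ for some $q\in X$, so (4.2) and the Cauchy–Schwarz inequality give
$$\rho_c\geq\mu(U'_c)-\sqrt{\mu(U'_c)}-O(\sigma).$$
Up to an error of $O(\sigma)$, we therefore have the following lower bounds on $\rho_c$.

| | $c\leq r-3$ | $c=r-2$ | $c=r-1$ | $c=r$ |
|---|---|---|---|---|
| $p=r-1$ | $3/2$ | $1$ | $1/2$ | $2$ |
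| $p=r-2$ | $3/2$ | $1$ | $3-\sqrt3$ | $2-\sqrt2$ |

In particular, each $U_c$ is non-empty, and $J=(j_1,\dots,j_r)$ is a blue clique. Condition (4.1) holds for any $I$ containing a class whose entry in the table exceeds 1. For the other sets $I$, we use that $r\geq4$.

- If $p=r-1$, then $I\subset\{r-2,r-1\}$. As $s_{r-3}\geq s_{r-2}\geq s_{r-1}$, we have $s_{r-1}\leq1/3<1/2$ and $s_{r-2}+s_{r-1}\leq2/3<1$.
- If $p=r-2$, then $I\subset\{r-2,r\}$. As $s_{r-2}\leq s_{r-3}$ and $s_r\leq s_{r-1}$, we have $s_{r-2}+s_r\leq1/2<2-\sqrt2$.

Thus (4.1) holds, and $J$ is cheap.

By (4.3), any $r$ vertices of $X$ have a common blue neighbour in $X\setminus E$, so any $p$ have one in $X_T$. By Lemma 4.3, we can change $(q_1,\dots,q_p)$ into $(j_1,\dots,j_p)$ in at most $p^2$ steps, using vertices of $X_T$. Appending $q_{p+1},\dots,q_r$ gives an admissible clique at each step. Now replace $q_c$ by $j_c$ for $c=p+1,\dots,r$ in turn. If $p=r-2$, the intermediate sequence $(j_1,\dots,j_{r-1},q_r)$ is an admissible clique because $d_B(q_r,j_{r-1})=w_{r-1}(j_{r-1})>0$. We have used at most $p^2+2\leq L$ steps, so $J$ is reachable and $Q$ is $\sigma$-rich.

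**Case (iii).** Here we must use the vertices outside $X$ as well. We will truncate the terms of Lemma 2.6, which preserves the inequality and prevents any one non-neighbourhood from carrying much weight.

**Claim 4.4.** *We have $\mu(\overline N_B(x))\leq r+2$ for each $x\in X$, and $\mu(\overline N_R(y))\leq r+2$ for each $y\in Y$.*

*Proof of Claim 4.4.* Suppose the first bound fails for some $x\in X$. By (4.2), the set $U=Y\cap\overline N_B(x)$ has mass at least $r+1/2$. Let $u=d_R(x,\cdot)^k\mathbf 1_U$, so that $\int u\geq r+1/2-k\sigma$ by complementarity. For each $j\in U$, the version of (4.2) for $Y$ gives $\int_{\overline N_R(j)}u\leq1+O(\sigma)$. Thus $u$ is tileable in red, and Lemma 4.2(ii) gives a contradiction. This argument did not use the bound on $\mu(X)$, so the second statement follows symmetrically. ∎

For $x\in X$, consider $u_x=\min\{d_R(x,\cdot)^k,k2^{1-k}\}$. Any vertex $j$ which is unlooped in red lies in $Y$, and so
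$$\int_{\overline N_R(j)}u_x\leq(r+2)k2^{1-k}\leq1/r.$$
By Lemma 4.2(ii), $u_x$ is not tileable in red, so $\int u_x<1+2\sigma$. By complementarity, for each $x\in X$,
$$\int\min\{(1-d_B(x,\cdot))^k,k2^{1-k}\}\leq1+O(\sigma).\tag{4.5}$$

Let $Y_0=\{j\in[m]:\mu(N_B(j)\cap X)<k+r\}$. These vertices may be unreachable in blue, so we choose $Q$ to compensate for losing them. Let
$$X'=\{x\in X:\mu(N_B(x)\cap Y_0)\leq\mu(Y_0)/2\}.$$
Counting blue-adjacent pairs in $X\times Y_0$ shows that $\mu(X\setminus X')\leq2(k+r)$. As $\mu(X)\geq2^{k-1}\geq4kr$, we have $\mu(X')\geq r$. Using (4.2), greedily choose a blue clique $Q$ in $X'$.

Take any request, and let
$$u=\min\{w,2^{1-k}\}\mathbf 1_{[m]\setminus Y_0}\qquad\text{and}\qquad g=\frac1k\sum_{i\in[k]}\min\{(1-d_B(q_{t_i},\cdot))^k,k2^{1-k}\}.$$
Outside $Y_0$ we have $u+g\geq2^{1-k}$. Indeed, this is immediate if any of the minima is attained by its second argument, and otherwise it is Lemma 2.6. As $Q$ lies in $X'$ and $k2^{1-k}\leq1$, we also have
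$$\int_{Y_0}g\geq k2^{1-k}\mu(Y_0)/2\geq2^{1-k}\mu(Y_0).$$
Therefore $\int(u+g)\geq2^{1-k}(\lambda-\sigma)$, and (4.5) gives
$$\int u\geq1+2^{1-k}\alpha-O(\sigma)\geq1+2\sigma.$$
Any vertex $j$ which is unlooped in blue lies in $X$, so Claim 4.4 gives $\int_{\overline N_B(j)}u\leq(r+2)2^{1-k}\leq1/r$. Hence $u$ is tileable in blue. By Lemma 4.2(i), there is a cheap blue clique $J$ in the support of $u$ which contains at most one distinct vertex of $Y$.

If $J$ contains no vertex of $Y$, then it lies in $X_T$ and is reachable by **R**. Otherwise, let $y$ be that vertex. The entries of $J$ not equal to $y$ lie in $X_T\cap N_B(y)$. As $u(y)>0$, we have $\mu(N_B(y)\cap X)\geq k+r$. By (4.2), any $r-1$ vertices of $X$ thus have a common blue neighbour in $X_T\cap N_B(y)$. We can therefore greedily replace the entries equal to $y$ to get a blue clique $J'$ in $X_T\cap N_B(y)$.

By **R**, we can reach $J'$ in at most $r^2$ steps. As $y$ is looped in blue and is blue-adjacent to every entry of $J'$, we can then restore the entries equal to $y$ one at a time, through admissible cliques. This takes at most $r^2+r\leq L$ steps in all. Thus $J$ is reachable and $Q$ is $\sigma$-rich, which is the final contradiction. ∎
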